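# A slope-free control theorem for overconvergent Siegel modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an overconvergent Siegel modular form of genus $g\ge 2$ and arbitrary $p$-adic weight. We prove that $f$ is classical if its Fourier coefficients lie in a number field, have bounded denominators, and grow polynomially at the archimedean places. There is no condition on the slope, the weight or the radius of overconvergence, and $f$ need not be an eigenform. In classical weight, subexponential growth suffices, and this is optimal.

## 1. Introduction

**(1.1) Motivation.** Canonical subgroups of abelian varieties were developed in order to extend the theory of overconvergent modular forms to Shimura varieties of higher dimension. In constructing them in every level, Rabinoff [Ra] named two goals: to locate the classical forms inside $p$-adic families, and to generalize the control theorems of Coleman [Co] and Kassaei [Ka]. On Siegel varieties the families have since been built by Andreatta, Iovita and Pilloni [AIP], using the canonical subgroups of Fargues [Fa].

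**(1.2)** In this paper we characterize the classical forms among all overconvergent Siegel forms. A classical form with algebraic Fourier coefficients has bounded denominators, and all conjugates of its coefficients grow polynomially. We show that no other overconvergent form has these properties.

**(1.3)** The known control theorems concern eigenforms and are of two kinds. The first kind assumes that the slope is small compared with the weight. See Bijakowski–Pilloni–Stroh [BPS] and [AIP], and Boxer–Pilloni [BP] for higher coherent cohomology. The second kind starts from the Galois representation. It goes back to Buzzard–Taylor [BT], and includes the theorems of Pan [Pa] for modular curves, of Jiang [Ji] for Hilbert modular varieties, and of Boxer–Calegari–Gee–Pilloni [BCGP] for ordinary forms of genus two.

To our knowledge, neither kind covers Siegel forms of arbitrary slope and weight. Our criterion does, and its proof uses no Hecke operators or Galois representations.

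**(1.4) Overview of results.** Fix $g\ge2$, a prime $p$, and embeddings of $\overline{\mathbf Q}$ into $\mathbf C$ and $\mathbf C_p$. Let $\mathfrak H$ be the Siegel upper half space. Put $q^T=e^{2\pi i\operatorname{tr}(T\tau)}$, and for $\gamma\in\mathrm{Sp}_{2g}$ in block form put $J(\gamma,\tau)=\gamma_{21}\tau+\gamma_{22}$. Let $\vartheta(\tau)=\sum_{n\in\mathbf Z^g}e^{2\pi i\,n^t\tau n}$.

A *classical form* is a holomorphic map $F:\mathfrak H\to V$ satisfying
$$F(\gamma\tau)=\big(\vartheta(\gamma\tau)/\vartheta(\tau)\big)^{\epsilon}\rho(J(\gamma,\tau))F(\tau)$$
on a congruence subgroup. Here $(\rho,V)$ is an algebraic representation of $\mathrm{GL}_g$ and $\epsilon\in\{0,1\}$. The weight of $F$ is $\rho\otimes\det^{\epsilon/2}$. A $q$-series is *classical* if it is a finite sum of components of classical forms.

A series $\sum a_Tq^T$ is *arithmetic* if there are a number field $E$, integers $m,\alpha\ge1$ and a constant $C$ such that
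$$ma_T\in\mathcal O_E,\qquad |\sigma(a_T)|\le C(1+\operatorname{tr}T)^\alpha$$
for all $T$ and all $\sigma:E\to\mathbf C$. Classical series with algebraic coefficients are arithmetic [Sh].

Overconvergent forms are defined in (3.2). They include the forms of [AIP], of every weight $\kappa:(\mathbf Z_p^\times)^g\to\mathbf C_p^\times$, cuspidal or not. Our main result is the following.

**Theorem 1.5.** *Let $f$ be the $q$-expansion of an overconvergent Siegel modular form of genus $g\ge2$ and any $p$-adic weight. If $f$ is arithmetic, then $f$ is classical.*

In particular, the Fourier coefficients control the weight.

**Corollary 1.6.** *Suppose that an overconvergent form of weight $\kappa$ has a nonzero arithmetic $q$-expansion. Then the derivative $(k_1,\dots,k_g)\in\mathbf C_p^g$ of $\kappa$ satisfies $k_i\in\frac12\mathbf Z$ and $k_i-k_{i+1}\in\mathbf Z_{\ge0}$.*

In classical weight the growth condition can be replaced by convergence.

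**Theorem 1.7.** *Let $\rho$ be an algebraic representation of $\mathrm{GL}_g$, $g\ge2$. Let $F$ be an overconvergent section of the automorphic bundle of weight $\rho$, with Fourier coefficients in $\mathcal O_E$ for a number field $E$. If every conjugate of its $q$-expansion converges absolutely on $\mathfrak H$, then $F$ is a classical form of weight $\rho$.*

Thus if a non-classical form of weight $\rho$ has coefficients in $\mathcal O_E$, some conjugate of these grows exponentially in $\operatorname{tr}T$ along a subsequence.

**(1.8)** We outline the proof of Theorem 1.5. By the theory of canonical subgroups, an overconvergent form is an analytic function near the Igusa tower in the frame bundle $\mathcal T$ of the Hodge bundle. We learned this point of view from [AIP], [GPR] and [GHH]. We keep only the germ of the function at one Berkovich point (§3).

In §5 we bound the number of independent truncated $q$-expansions that can be built from such germs. Together with a zero estimate (§4), this shows that an arithmetic germ is an algebraic function on $\mathcal T$ (§6). In §7 we show that it generates a finite-dimensional representation of $\mathfrak{sl}_g$. In §8 the congruence subgroup property and a theorem of Deligne finish the proof. Theorem 1.7 is proved in §9.

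Several of the ideas are borrowed.

- Algebraicity criteria of Borel–Dwork type are due to the Chudnovskys, André [An] and Bost; see [BC].
- Overconvergence of elliptic modular forms was used as a source of Diophantine estimates by Calegari [Ca].
- Passing through algebraicity to modularity is the strategy of Bruinier–Westerholt-Raum [BW], and in a different way of Calegari–Dimitrov–Tang [CDT].
- Our determinant is a variant of that of Bombieri–Pila [BoP]; see [BK] for a rigid analytic version.
- The resultant argument imitates Gelfond's criterion, and the finite differences go back to Pólya.

**Remark 1.9.**

(i) Overconvergence is needed. The first derivatives of a nonconstant scalar form are arithmetic $p$-adic modular forms [BN], but they are not classical. By Theorem 1.5 they are not overconvergent; compare [CGJ] for $g=1$.

(ii) Theorem 1.7 fails for exponential growth. Let $G$ be a scalar form of positive weight, with integer coefficients and constant term $1$. Then $1/G$ is overconvergent in the sense of (3.2), has integer coefficients of at most exponential growth, and is not classical.

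(iii) The hypothesis concerns Fourier coefficients, which for $g\ge2$ are not determined by Hecke eigenvalues. We do not obtain a criterion in terms of eigenvalues alone. We also do not keep track of the level of the resulting classical form.

**(1.10) General notation.** Put $d=g(g+1)/2$ and $e=d+g^2$. We fix a level $N\ge3$, which may be divisible by $p$. The letter $C$ denotes a constant that may change from line to line. We will use the following form of the product formula: if $a\in\mathcal O_E$ is nonzero and all its complex conjugates have absolute value at most $H$, then
$$|a|_p\ge H^{-[E:\mathbf Q]}.\tag{1.10.1}$$

## 2. Generalities concerning Siegel modular forms

**(2.1)** For a domain $R$, let $R[[q]]$ be the ring of series $\sum a_Tq^T$ indexed by the positive semidefinite symmetric matrices $T\in\frac1{2N}M_g(\mathbf Z)$. There are $O(n^d)$ indices of trace at most $n$. The function
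$$\operatorname{ord}f=\min\{\operatorname{tr}T: a_T\ne0\}$$
is a valuation on $R[[q]]$.

For $f\in\mathbf C[[q]]$ and $y>0$ put $\|f\|_y=\sum|a_T|e^{-y\operatorname{tr}T}$. This is submultiplicative, and $|a_T|\le e^{y\operatorname{tr}T}\|f\|_y$. If $f$ is arithmetic, then each of its conjugates satisfies
$$\|f^\sigma\|_y\le y^{-C}\qquad(0<y\le\tfrac12).\tag{2.1.1}$$
Taking $y=1/n$ shows that the arithmetic series form a $\overline{\mathbf Q}$-algebra. It also gives the following bound.

**(2.1.2)** *Fix finitely many arithmetic series. For $D\ge1$ and $n\ge2$, the coefficients of trace at most $n$ of a monomial of degree at most $D$ in them have all conjugates bounded by $n^{CD}$.*

**(2.2)** Let $X$ be the connected Siegel variety over $\overline{\mathbf Q}$ with $X(\mathbf C)=\Gamma(N)\backslash\mathfrak H$. Let $\mathcal T\to X$ be the frame bundle of the Hodge bundle $\omega$. These are smooth varieties of dimensions $d$ and $e$. We have
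$$\mathcal T(\mathbf C)=\Gamma(N)\backslash(\mathfrak H\times\mathrm{GL}_g(\mathbf C)),\qquad\gamma(\tau,b)=(\gamma\tau,\ bJ(\gamma,\tau)^{-1}),$$
and $\mathrm{GL}_g$ acts by left multiplication on $b$.

A form $F$ of weight $\rho$ and level $N$ defines the vector of functions $\rho(b)F(\tau)$ on $\mathcal T$. The components of these vectors span $\mathcal O(\mathcal T)$. The $q$-expansion of $x\in\mathcal O(\mathcal T)$ is the Fourier series of $x(\tau,1)$. Note that
$$x(\gamma\tau,1)=x(\tau,J(\gamma,\tau))\qquad(\gamma\in\Gamma(N)).\tag{2.2.1}$$

Each $Z\in\mathfrak{gl}_g$ defines a derivation $(Z\Phi)(z)=\frac{d}{dt}\Phi(\exp(tZ)z)|_{t=0}$. We write $\partial$ for the derivation attached to the identity matrix. A scalar form of weight $k$ is killed by $\mathfrak{sl}_g$ and has $\partial$-eigenvalue $gk$.

**(2.3)** We use the following known results.

(a) The line bundle $\det\omega$ is ample [FC, Ch. V]. Hence $\mathcal T$ is quasi-affine. Also, for each $(\rho,V)$ and all large $k$, the forms of weight $\rho\otimes\det^k$ span $V$ at a general point of $\mathfrak H$.

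(b) The $q$-expansions of the elements of $\mathcal O(\mathcal T)$ are arithmetic [FC, Ch. V], [Sh].

(c) (Siegel; see [Fr, Ch. I].) A nonzero scalar form of weight $k$ and level $N$ has order at most $Ck$, where $C$ depends only on $g$ and $N$.

(d) (Mennicke; Bass–Milnor–Serre [BMS].) Every subgroup of finite index in $\mathrm{Sp}_{2g}(\mathbf Z)$ is a congruence subgroup.

(e) (Deligne [De]; see also [FH].) Let $k\in\mathbf R$. If $\chi(\gamma)\det J(\gamma,\tau)^k$, with $|\chi(\gamma)|=1$, is a factor of automorphy on a subgroup of finite index in $\mathrm{Sp}_{2g}(\mathbf Z)$, then $2k\in\mathbf Z$.

**(2.4)** By (a) and (b) we may fix algebraically independent functions $x_1,\dots,x_e\in\mathcal O(\mathcal T)$ that are polynomial in $b$ and whose Fourier coefficients are algebraic integers. We write $x=(x_1,\dots,x_e)$.

## 3. Overconvergent forms as analytic germs

**(3.1)** Let $\mathcal B\subset\mathbf C_p[[q]]$ be the Banach algebra of series with bounded coefficients. Its supremum norm is multiplicative, because it is the limit as $r\to1^-$ of the Gauss norms $\max|a_T|_p\,r^{\operatorname{tr}T}$. Let $\mathcal K$ be the completion of the fraction field of $\mathcal B$. Then $\mathcal B$ is closed in $\mathcal K$.

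The group $\Gamma(N)$ is Zariski dense in $\mathrm{Sp}_{2g}$. So for fixed $\tau$ the matrices $J(\gamma,\tau)$ are Zariski dense in $\mathrm{GL}_g$, and by (2.2.1) the $q$-expansion map is injective on $\mathcal O(\mathcal T)$. It therefore extends to an embedding $\overline{\mathbf Q}(\mathcal T)\to\mathcal K$, that is, to a point
$$\xi\in\mathcal T(\mathcal K).$$
This point is Mumford's abelian variety $\mathbf G_m^g/q^{\mathbf Z^g}$ with the frame $(dt_i/t_i)$. Let $\eta\in X(\mathcal K)$ be its image. We use the same letters for the underlying points of the Berkovich analytifications over $\mathbf C_p$. Let $\mathcal O_\xi$ be the analytic local ring of $\mathcal T$ at $\xi$.

Let $U\in\mathrm{SL}_g(\mathbf Z)$ with $U\equiv1\pmod N$. The map
$$\sigma_U\Big(\sum a_Tq^T\Big)=\sum a_{UTU^t}\,q^T$$
extends to an isometric $\mathbf C_p$-automorphism of $\mathcal K$. Applying (2.2.1) to $\gamma=\operatorname{diag}((U^t)^{-1},U)$ gives $U\xi=\sigma_U(\xi)$. Hence
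$$\Phi(U\xi)=\sigma_U(\Phi(\xi))\qquad(\Phi\in\mathcal O_\xi).\tag{3.1.1}$$

**Definition 3.2.** An *overconvergent form* is a germ $\Phi\in\mathcal O_\xi$ such that $\partial\Phi=u\Phi$ for some $u\in\mathbf C_p$. Its *$q$-expansion* is $\Phi(\xi)$.

An *overconvergent section* of an automorphic bundle is an analytic section on a neighborhood of $\eta$. Its $q$-expansion is its value in the frame $\xi$.

**(3.3)** These conditions are weaker than the usual ones. Mumford's abelian variety has good ordinary reduction over $\mathcal K$, with canonical subgroups $\mu_{p^n}^g$. So $\eta$ is an interior point of each strict neighborhood of the ordinary locus.

For $p$-adic weights we recall the construction of [AIP]. Take $N$ divisible by $p^n$. Near $\eta$ the Hasse invariant is small, so the level-$n$ canonical subgroup exists [Ra], [Fa], and the level structure trivializes its dual. The Hodge–Tate map then gives a basis modulo $p^w$ of a modification of the integral Hodge bundle, for suitable $w<n$. The frames lifting this basis form an analytic domain in $\mathcal T^{\rm an}$. The frame $(dt_i/t_i)$ agrees with the Hodge–Tate basis modulo $p^n$, so $\xi$ lies in the interior of this domain.

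A form of weight $\kappa$ in the sense of [AIP] gives an analytic function on this domain. It is a highest weight vector for $\mathfrak{gl}_g$, of weight the derivative of $\kappa$ in the usual normalization. In particular it is an eigenfunction of $\partial$, so its germ satisfies Definition 3.2.

**Definition 3.4.** An *inner chart* is a $\mathbf C_p$-affinoid algebra $A$ with a bounded homomorphism $\operatorname{ev}:A\to\mathcal K$, such that $A$ has a system of affinoid generators $a_j$ with $|\operatorname{ev}(a_j)|<1$.

The quotient of an inner chart by an ideal contained in $\ker(\operatorname{ev})$ is again an inner chart.

**Lemma 3.5.** *Let $Y$ be a smooth variety of dimension $m$ over $\mathbf C_p$, and let $z\in Y(\mathcal K)$. Every neighborhood of $z$ in $Y^{\rm an}$ contains an affinoid neighborhood whose algebra is a domain of dimension $m$ and an inner chart for evaluation at $z$.*

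*Proof.* We may assume that $Y$ is affine, and that the neighborhood is defined by finitely many strict upper and lower bounds on absolute values of regular functions. Inverting the functions that are bounded below turns all the conditions into upper bounds.

Now add generators of $\mathcal O(Y)$ and rescale by constants. We obtain generators $a_j$ of $\mathcal O(Y)$ with $|a_j(z)|<1$, such that the affinoid $\{|a_j|\le1\text{ for all }j\}$ lies in the given neighborhood. Take its connected component containing $z$. ∎

## 4. A zero estimate

**(4.1)** A polynomial in $x_1,\dots,x_e$ is a sum of components of forms of different weights, so (2.3)(c) does not apply to it. The following weaker bound will suffice.

**Proposition 4.2.** *There is a constant $c$ such that $\operatorname{ord}P(x)\le D^c$ for all $D\ge2$ and all nonzero $P\in\mathbf C[X_1,\dots,X_e]$ of degree at most $D$.*

*Proof.* Scale $P$ so that the absolute values of its coefficients add up to $1$. We first find a point of $\mathfrak H$, not too near the boundary, at which $P(x)$ is not too small.

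**(4.2.1)** The maps $w\mapsto N\langle w,v\rangle v$, for $v\in\mathbf Z^{2g}$, have square zero and span $\mathfrak{sp}_{2g}$. Choose a basis $Z_1,\dots,Z_s$ among them, and put
$$\gamma(t)=\prod_i(1+t_iZ_i).$$
Then $\gamma(\mathbf Z^s)\subset\Gamma(N)$, and $\gamma:\mathbf C^s\to\mathrm{Sp}_{2g}(\mathbf C)$ is a local isomorphism at $0$. Define
$$\Psi:\mathfrak H\times\mathbf C^s\to\mathbf C^e,\qquad\Psi(\tau,t)=x(\tau,J(\gamma(t),\tau)).$$
This map is holomorphic, and polynomial in $t$.

The map $(\tau,t)\mapsto(\tau,J(\gamma(t),\tau))$ is a submersion near $t=0$, and $x$ is a submersion on a dense open set. So if $\Omega\subset\mathfrak H$ is a fixed compact ball, the image of $\Omega\times\{|t_i|\le1\}$ under $\Psi$ contains a polydisc. By Cauchy's inequalities, $|P\circ\Psi|\ge C^{-D}$ at some point of $\Omega\times\{|t_i|\le1\}$.

**(4.2.2)** The function $P\circ\Psi$ has degree at most $m$ in each $t_i$, for some $m\le CD$. The Lagrange polynomials for the nodes $0,\dots,m$ are bounded by $(m+1)2^m$ on the unit disc. Hence $|P(\Psi(\tau,t))|\ge C^{-D}$ for some $\tau\in\Omega$ and some $t\in\{0,\dots,m\}^s$.

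Put $\tau'=\gamma(t)\tau$. By (2.2.1),
$$|P(x(\tau',1))|\ge C^{-D}.$$

**(4.2.3)** The entries of $J=J(\gamma(t),\tau)$ are at most $D^C$ in absolute value, and $\operatorname{Im}\tau'=(\bar J^{\,t})^{-1}(\operatorname{Im}\tau)J^{-1}$. So the eigenvalues of $\pi\operatorname{Im}\tau'$ are at least $y=D^{-C}$, and we may assume $y\le\frac12$.

Let $n=\operatorname{ord}P(x)$. By (2.1.1),
$$|P(x(\tau',1))|\le\|P(x)\|_{2y}\le e^{-yn}\|P(x)\|_y\le e^{-yn}y^{-CD}.$$
Comparing with (4.2.2) gives $yn\le CD\log D$, which proves the proposition. ∎

## 5. Counting independent $q$-expansions

**(5.1)** The next result is the main use of overconvergence. The space of all series truncated at trace $n$ has dimension of order $n^d$. We show that arithmetic germs span a far smaller subspace.

**Proposition 5.2.** *Let $A$ be an inner chart of dimension at most $m$, let $\varphi_1,\dots,\varphi_s\in\operatorname{ev}(A)$, and let $E$ be a number field. There is a constant $C$ with the following property.*

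*Let $D,B\ge1$ and $n\ge2$, and let $G\in\mathcal K$ with $|G|\le1$. Suppose that $f_1,\dots,f_r\in\mathcal O_E[[q]]$ satisfy:*

1. *each $f_i$ is $G$ times a monomial of degree at most $D$ in the $\varphi_j$;*
2. *all conjugates of their coefficients of trace at most $n$ are bounded by $\exp(B)$;*
3. *their truncations to trace at most $n$ are linearly independent.*

*Then $r\le C(D+B+\log n)^m$.*

*Proof.* We estimate a determinant from both sides.

**(5.2.1)** Write $A$ as a quotient of a Tate algebra by means of the generators $a_j$ of Definition 3.4. By Noether normalization [BGR, 6.1.2], $A$ is finite over a Tate subalgebra $\mathbf C_p\langle z_1,\dots,z_{m'}\rangle$ with $m'\le m$, where each $z_i$ is a power series of Gauss norm at most $1$ in the $a_j$. After subtracting constant terms we have $|\operatorname{ev}(z_i)|\le\delta$ for some $\delta\in(0,1)$.

Let $w_1,\dots,w_t$ be module generators of $A$. By the open mapping theorem, each $a\in A$ can be written as $\sum c_j(z)w_j$ with $\|c_j\|\le C\|a\|$. A monomial of degree at most $D$ in fixed lifts of the $\varphi_j$ has norm at most $C^D$.

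Let $l\ge1$, and discard the terms of degree at least $l$ in $z$. We find that each $f_i$ lies within $C^D\delta^l$ of the subspace $W\subset\mathcal K$ spanned by the elements $G\operatorname{ev}(z^\nu w_j)$ with $|\nu|<l$. We have $\dim W\le tl^m$.

**(5.2.2)** Choose $T_1,\dots,T_r$ of trace at most $n$ such that the matrix $\mathbf M=(a_{T_j}(f_i))$ is invertible. The functionals $a_{T_j}$ have norm at most $1$ on the span of the $f_i$. They extend with norm at most $2$ to the finite-dimensional normed space spanned by the $f_i$ and $W$.

Hence $\mathbf M=\mathbf M_1+\mathbf M_2$, where $\mathbf M_1$ has rank at most $tl^m$ and the entries of $\mathbf M_2$ are bounded by $\varepsilon=2C^D\delta^l$.

Suppose that $\varepsilon\le1$ and $r\ge2tl^m$. Then the entries of $\mathbf M_1$ are bounded by $1$. Expand $\det\mathbf M$ multilinearly in the rows. Every nonzero term uses at least $r/2$ rows of $\mathbf M_2$, so
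$$|\det\mathbf M|_p\le\varepsilon^{r/2}.$$

**(5.2.3)** On the other hand, (1.10.1) gives
$$|\det\mathbf M|_p\ge(r\exp B)^{-r[E:\mathbf Q]}.$$
Since $r=O(n^d)$, we can choose $l\le C(D+B+\log n)$ so that $\varepsilon<(r\exp B)^{-2[E:\mathbf Q]}$. The two estimates are then incompatible. Therefore $r<2tl^m$. ∎

## 6. Algebraicity of arithmetic germs

**(6.1)** Let $\mathcal A\subset\mathcal O_\xi$ be the $\overline{\mathbf Q}$-algebra of germs whose value at $\xi$ is an arithmetic series. It contains $\mathcal O(\mathcal T)$. No condition on the weight is imposed in this section or the next.

**Proposition 6.2.** *Evaluation at $\xi$ is injective on $\mathcal O_\xi$. Thus $\mathcal O_\xi$ is a field, and it contains $\mathbf C_p(\mathcal T)$.*

*Proof.* Suppose that $\Phi\ne0$ and $\Phi(\xi)=0$. By Lemma 3.5, $\Phi$ lies in an inner chart $A$ that is a domain of dimension $e$. Then $A/(\Phi)$ is an inner chart of dimension at most $e-1$.

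By Proposition 4.2, the monomials of degree at most $D$ in $x_1,\dots,x_e$ remain independent when truncated at trace $n=D^c$. Apply Proposition 5.2 to $A/(\Phi)$, with $G=1$ and with $B=CD\log n$ as given by (2.1.2). We get
$$\binom{D+e}{e}\le C(D\log D)^{e-1},$$
which is false for large $D$. The last assertion follows because the kernel of evaluation is the maximal ideal. ∎

**Theorem 6.3.** *Every element of $\mathcal A$ is algebraic over $\overline{\mathbf Q}(\mathcal T)$.*

*Proof.* Let $\Phi\in\mathcal A$ and $f=\Phi(\xi)$. After scaling, $f$ and the $x_i$ have coefficients in $\mathcal O_E$ for some number field $E$.

**(6.3.1)** Apply Proposition 5.2 to an inner chart of dimension $e$ containing $\Phi$. The monomials of degree at most $D$ in $x_1,\dots,x_e,f$, truncated at trace $n$, span a space of dimension at most $C(D\log n)^e$. There are at least $D^{e+1}/(e+1)!$ such monomials.

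So, with $D_n=\lceil C'(\log n)^e\rceil$ for a suitable $C'$, there is a nonzero $P_n\in E[X_1,\dots,X_e,Y]$ of degree at most $D_n$ with $\operatorname{ord}P_n(x,f)>n$. Some irreducible factor $Q_n$ of $P_n$ satisfies
$$\operatorname{ord}Q_n(x,f)>n/D_n.$$
For large $n$ this exceeds $D_n^c$, so $Q_n$ involves $Y$ by Proposition 4.2.

**(6.3.2)** Suppose that $Q_n$ and $Q_{n+1}$ are not proportional. Their resultant $R$ with respect to $Y$ is then a nonzero polynomial in $X_1,\dots,X_e$ of degree at most $2D_{n+1}^2$. It lies in the ideal $(Q_n,Q_{n+1})$. Using Proposition 4.2 again,
$$n/D_{n+1}<\operatorname{ord}R(x)\le(2D_{n+1}^2)^c.$$
This is impossible for large $n$.

Hence all but finitely many $Q_n$ are proportional to one polynomial $Q$. Since $n/D_n\to\infty$, we have $Q(x,f)=0$. Then $Q(x,\Phi)=0$ by Proposition 6.2. ∎

## 7. The action of $\mathfrak{sl}_g$

**(7.1)** A form of $p$-adic weight generates a representation of $\mathfrak{sl}_g$ that is in general infinite-dimensional. This cannot happen for arithmetic forms.

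**Lemma 7.2.** *Let $Z\in M_g(\mathbf Z)$ with $Z^2=0$. Then $Z$ preserves $\mathcal A$ and acts on it locally nilpotently.*

*Proof.* Let $\Phi\in\mathcal A$. We may assume that $f=\Phi(\xi)=\sum a_Tq^T$ has coefficients in $\mathcal O_E$. Let $\alpha$ be as in (1.4), and put $U(t)=1+tZ$.

For small $t$ we have
$$\Phi(U(t)\xi)=\sum_{m\ge0}c_mt^m,\qquad c_m=\frac{(Z^m\Phi)(\xi)}{m!}\in\mathcal K,$$
with $|c_m|\le Cr^{-m}$ for some $r>0$. Take $M=Np^s$ with $s$ so large that this expansion holds for $|t|_p\le|M|_p$ and
$$\delta:=|M|_p/r<2^{-[E:\mathbf Q]}.$$
By (3.1.1), for every $n\in\mathbf Z$,
$$\sum_mc_m(Mn)^m=\sigma_{U(Mn)}f\in\mathcal B.\tag{7.2.1}$$
Let $n$ tend to $0$ $p$-adically. Since $\mathcal B$ is closed in $\mathcal K$, induction on $m$ shows that $c_m\in\mathcal B$.

Fix $T$, and let $\beta(n)$ be the coefficient of $q^T$ in (7.2.1):
$$\beta(n)=a_{U(Mn)TU(Mn)^t}=\sum_ma_T(c_m)M^mn^m.$$
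By the first expression, $\beta(n)$ lies in $\mathcal O_E$ and its conjugates are $O(n^{2\alpha})$. Consider the finite differences
$$\Delta_j=\sum_{i=0}^j(-1)^{j-i}\binom ji\beta(i)\in\mathcal O_E.$$
Their conjugates are $O(2^jj^{2\alpha})$.

The $j$th difference of $n^m$ is an integer, and it vanishes for $m<j$. So the second expression for $\beta$ gives $|\Delta_j|_p\le C\delta^j$. By (1.10.1) and the choice of $\delta$, we have $\Delta_j=0$ for large $j$.

Thus $\beta$ agrees with a polynomial on $\mathbf Z_{\ge0}$, and its growth forces the degree to be at most $2\alpha$. A nonzero analytic function on the closed unit disc has finitely many zeros, so $a_T(c_m)=0$ for $m>2\alpha$. This bound is independent of $T$. Hence $c_m=0$ for $m>2\alpha$, and $Z^{2\alpha+1}\Phi=0$ by Proposition 6.2.

Finally, interpolation in (7.2.1) expresses $(Z\Phi)(\xi)=c_1$ as a $\mathbf Q$-linear combination of the series $\sigma_{U(Mn)}f$ with $0\le n\le2\alpha$. These are arithmetic, so $Z\Phi\in\mathcal A$. ∎

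**Proposition 7.3.** *Every $\Phi\in\mathcal A$ lies in a finite-dimensional $\overline{\mathbf Q}$-subspace of $\mathcal A$ that is stable under $\mathfrak{sl}_g(\overline{\mathbf Q})$.*

*Proof.* The Lie algebra $\mathfrak{sl}_g$ has a basis $Z_1,\dots,Z_s$ of integer matrices of square zero. In terms of matrix units, take the $e_{ij}$ with $i\ne j$ and the matrices $e_{ii}-e_{jj}+e_{ij}-e_{ji}$ with $j=i+1$.

By the Poincaré–Birkhoff–Witt theorem, the module generated by $\Phi$ is spanned by the vectors $Z_1^{m_1}\cdots Z_s^{m_s}\Phi$. By Lemma 7.2 these lie in $\mathcal A$, and only finitely many are nonzero. ∎

## 8. Proof of the main theorem

**(8.1)** We will twice use the following observation. Let $\varphi$ be a meromorphic function on $\mathfrak H$ that is algebraic over $\mathbf C(X)$. The functions $\varphi\circ\gamma$, for $\gamma\in\Gamma(N)$, are roots of a single polynomial, so there are finitely many of them. By (2.3)(d), $\varphi$ is invariant under a congruence subgroup.

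We treat scalar weights first.

**Proposition 8.2.** *Let $h\in\mathcal A$ be nonzero and killed by $\mathfrak{sl}_g$, and suppose that $\partial h=gk\,h$ with $k\in\mathbf C_p$. Then $2k\in\mathbf Z$, and $h(\xi)$ is a classical scalar form of weight $k$.*

*Proof.* By Theorem 6.3, $h$ has a minimal equation
$$h^m+c_1h^{m-1}+\dots+c_m=0$$
over $\overline{\mathbf Q}(\mathcal T)$, with $c_m\ne0$. It remains minimal over $\mathbf C_p(\mathcal T)$, because $\overline{\mathbf Q}$ is algebraically closed.

Apply $Z\in\mathfrak{sl}_g$, or the operator $\partial-gkm$, to this equation. The result has smaller degree in $h$, so its coefficients vanish. In particular
$$Zc_m=0,\qquad\partial c_m=gkm\,c_m.$$
On a general fiber of $\mathcal T\to X$, the function $c_m$ is therefore a homogeneous rational function of $\det b$. So $km\in\mathbf Z$, and $c_m$ is a meromorphic scalar form of weight $km$.

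The element $\varphi=h^m/c_m$ is algebraic over $\overline{\mathbf Q}(\mathcal T)$ and is killed by $\mathfrak{gl}_g$. By the same argument, the coefficients of its minimal polynomial are $\mathrm{GL}_g$-invariant, so they lie in $\overline{\mathbf Q}(X)$.

Now take $q$-expansions. The series $h(\xi)$ is arithmetic, so it defines a nonzero holomorphic function $h(\tau)$ on $\mathfrak H$. After denominators are cleared, the equation of $\varphi$ is an identity among convergent series. It therefore holds for the corresponding functions on $\mathfrak H$.

By (8.1), $h(\tau)^m$ is modular of weight $km$ on a congruence subgroup $\Gamma$. Thus, after choosing branches,
$$h(\gamma\tau)=\chi(\gamma)\det J(\gamma,\tau)^k\,h(\tau),\qquad\chi(\gamma)^m=1\qquad(\gamma\in\Gamma).$$
By (2.3)(e), $2k\in\mathbf Z$. A power of $h/\vartheta^{2k}$ is then a modular function for a congruence subgroup. By (8.1) again, so is $h/\vartheta^{2k}$ itself. ∎

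**(8.3)** *Proof of Theorem 1.5.* Write $f=\Phi(\xi)$ with $\Phi\in\mathcal A$ and $\partial\Phi=u\Phi$. By Proposition 7.3, $\Phi$ generates a finite-dimensional $\mathfrak{sl}_g$-module inside $\mathcal A$. The operator $\partial$ commutes with $\mathfrak{sl}_g$, so it acts on this module by $u$. By complete reducibility it suffices to show that the $q$-expansions in each irreducible summand are classical.

Let $\mathbf\Phi$ be a column vector whose $r$ entries form a basis of such a summand. There is an irreducible algebraic representation $\rho$ of $\mathrm{GL}_g$ with
$$Z\mathbf\Phi=d\rho(Z)\mathbf\Phi\qquad(Z\in\mathfrak{sl}_g).$$
We may twist $\rho$ by any power of $\det$. So by (2.3)(a) we may assume that there are forms $G_1,\dots,G_r$ of weight $\rho$ over $\overline{\mathbf Q}$, regarded as vectors of functions on $\mathcal T$, such that
$$\Delta=\det(G_1,\dots,G_r)\ne0.$$
Then $\Delta$ is a scalar form, of weight $k_0$ say. Let $h_j\in\mathcal A$ be the determinant obtained by replacing $G_j$ with $\mathbf\Phi$. By Cramer's rule,
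$$\Delta\,\mathbf\Phi=\sum_jh_jG_j.\tag{8.3.1}$$

For $Z\in\mathfrak{sl}_g$ we have $Zh_j=\operatorname{tr}(d\rho(Z))\,h_j=0$. The nonzero $h_j$ are also eigenfunctions of $\partial$ with a common eigenvalue. By Proposition 8.2 their $q$-expansions are classical scalar forms of a common weight $k\in\frac12\mathbf Z$.

The vector $\mathbf\Phi(\xi)$ is holomorphic on $\mathfrak H$, because its entries are arithmetic. By (8.3.1) it transforms with weight $\rho\otimes\det^{k-k_0}$ under a congruence subgroup. So it is a classical form. ∎

**(8.4)** *Proof of Corollary 1.6.* By (3.3), the germ $\Phi$ is a highest weight vector of weight $(k_1,\dots,k_g)$. The module it generates is finite-dimensional, hence irreducible. By (8.3), $(k_1,\dots,k_g)$ is the highest weight of $\rho\otimes\det^{k-k_0}$, where $\rho$ is algebraic and $k-k_0\in\frac12\mathbf Z$. ∎

## 9. Elimination of polynomial growth in classical weight

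**(9.1)** In classical weight we can work on $X$ with homogeneous polynomials. Siegel's linear bound (2.3)(c) then replaces Proposition 4.2. Call $h\in\mathcal O_E[[q]]$ *convergent* if $\|h^\sigma\|_y<\infty$ for all $\sigma$ and all $y>0$.

**Proposition 9.2.** *Let $h$ be an overconvergent section of $(\det\omega)^k$, with $k\in\mathbf Z$, whose $q$-expansion lies in $\mathcal O_E[[q]]$ and is convergent. Then $h$ is a classical form of weight $k$.*

*Proof.* The function $h$ is holomorphic on $\mathfrak H$, so we are free to multiply it by a nonzero classical form, and to enlarge $E$. We may therefore assume that there are algebraically independent scalar forms $s_0,\dots,s_d$ of weight $k$ with coefficients in $\mathcal O_E$. By (8.1), it suffices to find a nonzero homogeneous polynomial $Q$ with $Q(s_0,\dots,s_d,h)=0$.

By (2.3)(c) there is a constant $C_0$ such that every nonzero homogeneous polynomial $R$ satisfies
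$$\operatorname{ord}R(s)\le C_0\deg R.\tag{9.2.1}$$

**(9.2.2)** Let $M\ge3$ and $K\ge1$ be integers, and let $L$ be large in terms of them. Consider the monomials in $s_0,\dots,s_d,h$ of total degree $L$ and of degree at most $K$ in $h$. There are at least $K(L/2)^d/d!$ of them.

Take $y=1/M$ in (2.1). The conjugates of their coefficients of trace at most $n=ML$ are bounded by
$$\exp(L)\,M^{CL}\max_\sigma\big(1+\|h^\sigma\|_{1/M}\big)^K\le\exp(C'L\log M),$$
where $C'$ is independent of $M$ and $K$.

Each monomial is $s_0^L$ times a monomial of degree at most $L$ in the functions $s_i/s_0$ and $h/s_0$. By Lemma 3.5 these functions lie in an inner chart of dimension $d$ at $\eta$. By Proposition 5.2, the truncations span a space of dimension at most $C_1(L\log M)^d$, with $C_1$ independent of $M$ and $K$.

**(9.2.3)** Put $K=\lfloor2^dd!\,C_1(\log M)^d\rfloor+1$, and fix $M$ so large that
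$$M-C_0>4C_0K^2.$$
For all large $L$, (9.2.2) gives a nonzero homogeneous $P_L\in E[X_0,\dots,X_d,Y]$ of degree $L$, and of degree at most $K$ in $Y$, with $\operatorname{ord}P_L(s,h)>ML$.

By (9.2.1), the irreducible factors of $P_L$ that are free of $Y$ contribute at most $C_0L$ to this order. There are at most $K$ other factors. One of them, say $Q_L$, satisfies
$$\operatorname{ord}Q_L(s,h)>(M-C_0)L/K>4C_0KL.$$

The resultant $R$ of $Q_L$ and $Q_{L+1}$ with respect to $Y$ is homogeneous of degree at most $2K(L+1)\le4KL$, and $\operatorname{ord}R(s)>4C_0KL$. By (9.2.1), $R=0$. Hence for large $L$ the $Q_L$ are all proportional to one polynomial $Q$, and $Q(s,h)=0$. ∎

**(9.3)** *Proof of Theorem 1.7.* Let $r=\dim\rho$. By (2.3)(a) and (b), for large $l$ there are classical forms $G_1,\dots,G_r$ of weight $\rho\otimes\det^l$, with integral coefficients, such that $\Delta=\det(G_1,\dots,G_r)\ne0$. Let $k_0$ be the weight of $\Delta$.

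Replacing $G_j$ by $F$ in this determinant gives an overconvergent section $h_j$ of $(\det\omega)^{k_0-l}$. Its $q$-expansion is integral and convergent, so it is classical by Proposition 9.2. Therefore
$$F=\sum_j(h_j/\Delta)\,G_j$$
transforms with weight $\rho$ under a congruence subgroup. It is holomorphic on $\mathfrak H$ by hypothesis, so it is a classical form. ∎

## References

[AIP] F. Andreatta, A. Iovita, V. Pilloni, *$p$-adic families of Siegel modular cuspforms*, Ann. of Math. 181 (2015).

[An] Y. André, *$G$-functions and geometry*, Vieweg, 1989.

[BC] J.-B. Bost, A. Chambert-Loir, *Analytic curves in algebraic varieties over number fields*, arXiv:math/0702593.

[BCGP] G. Boxer, F. Calegari, T. Gee, V. Pilloni, *Modularity theorems for abelian surfaces*, arXiv:2502.20645.

[BGR] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean analysis*, Springer, 1984.

[BK] G. Binyamini, F. Kato, *Rational points of rigid-analytic sets: a Pila–Wilkie type theorem*, arXiv:2203.10530.

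[BMS] H. Bass, J. Milnor, J.-P. Serre, *Solution of the congruence subgroup problem for $\mathrm{SL}_n$ ($n\ge3$) and $\mathrm{Sp}_{2n}$ ($n\ge2$)*, Publ. Math. IHÉS 33 (1967).

[BN] S. Böcherer, S. Nagaoka, *On $p$-adic properties of Siegel modular forms*, arXiv:1305.0604.

[BoP] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989).

[BP] G. Boxer, V. Pilloni, *Higher Coleman theory*, arXiv:2110.10251.

[BPS] S. Bijakowski, V. Pilloni, B. Stroh, *Classicité de formes modulaires surconvergentes*, Ann. of Math. 183 (2016).

[BT] K. Buzzard, R. Taylor, *Companion forms and weight one forms*, Ann. of Math. 149 (1999).

[BW] J. H. Bruinier, M. Westerholt-Raum, *Kudla's modularity conjecture and formal Fourier–Jacobi series*, Forum Math. Pi 3 (2015).

[Ca] F. Calegari, *Irrationality of certain $p$-adic periods for small $p$*, Int. Math. Res. Not. (2005).

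[CDT] F. Calegari, V. Dimitrov, Y. Tang, *The unbounded denominators conjecture*, J. Amer. Math. Soc. 38 (2025).

[CGJ] R. Coleman, F. Gouvêa, N. Jochnowitz, *$E_2$, $\Theta$, and overconvergence*, Int. Math. Res. Not. (1995).

[Co] R. Coleman, *Classical and overconvergent modular forms*, Invent. Math. 124 (1996).

[De] P. Deligne, *Extensions centrales non résiduellement finies de groupes arithmétiques*, C. R. Acad. Sci. Paris 287 (1978).

[Fa] L. Fargues, *La filtration canonique des points de torsion des groupes $p$-divisibles*, Ann. Sci. Éc. Norm. Supér. 44 (2011).

[FC] G. Faltings, C.-L. Chai, *Degeneration of abelian varieties*, Springer, 1990.

[FH] E. Freitag, A. Hauffe-Waschbüsch, *Multiplier systems for Siegel modular groups*, arXiv:2009.06455.

[Fr] E. Freitag, *Siegelsche Modulfunktionen*, Springer, 1983.

[GHH] A. Graham, P. van Hoften, S. Howe, *$p$-adic Maass–Shimura operators on $\mu$-ordinary Igusa varieties*, arXiv:2607.07427.

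[GPR] A. Graham, V. Pilloni, J. Rodrigues Jacinto, *$p$-adic interpolation of Gauss–Manin connections on nearly overconvergent modular forms and $p$-adic $L$-functions*, arXiv:2311.14438.

[Ji] Y. Jiang, *Classicality for Hilbert modular forms*, arXiv:2605.18426.

[Ka] P. Kassaei, *A gluing lemma and overconvergent modular forms*, Duke Math. J. 132 (2006).

[Pa] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves*, Forum Math. Pi 10 (2022).

[Ra] J. Rabinoff, *Higher-level canonical subgroups for $p$-divisible groups*, J. Inst. Math. Jussieu 11 (2012).

[Sh] G. Shimura, *Arithmeticity in the theory of automorphic forms*, Amer. Math. Soc., 2000.
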